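\documentclass[10pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}

\title{On the failure of uniqueness below $L^2$\\ for self-gravitating matter in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unforced gravitational Vlasov--Poisson system in one space dimension, on the line and on the circle. We construct a nonnegative, compactly supported initial datum which is smooth away from one point, belongs to $L^p$ for every $p<2$, and gives rise to a continuum of Lagrangian, energy conserving solutions. The range $p<2$ is optimal. The construction passes a perturbation from small to large scales through an infinite sequence of unstable three-body motions.
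\end{abstract}

\section{Introduction}

A collisionless gas of parallel self-gravitating sheets is described by a distribution function $f(t,x,v)\ge0$ solving
\begin{equation}\label{eq:VP}
\partial_tf+v\,\partial_xf+E\,\partial_vf=0,\qquad E=-K*\rho,\qquad \rho=\int_\R f\,dv .
\end{equation}
For an isolated system, $x\in\R$ and $K(x)=\frac12\sign x$. For a periodic one, $x\in\T=\R/\Z$ and $K(x)=\frac12-x$ on $(0,1)$. A \emph{weak solution} is a narrowly continuous curve of nonnegative integrable functions which solves \eqref{eq:VP} in the sense of distributions. The field is bounded by half the total mass, so the equation makes sense without further assumptions. We study two questions.

\smallskip
\textbf{Q1}: \emph{Does an integrable initial datum $f_0$ of finite energy determine the solution, at least among those which are transported by a flow and conserve the energy?}

\smallskip
\textbf{Q2}: \emph{If not, for which exponents $p$ is uniqueness restored by the assumption $f_0\in L^p$?}
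\smallskip

Global classical solutions in one dimension go back to Iordanskii \cite{Io}, and solutions with measure data to Zheng and Majda \cite{ZM}. Both works concern plasmas, where the force has the opposite sign. The usual uniqueness criteria involve the macroscopic density $\rho$. Loeper \cite{Loe} asks that it be bounded, and Miot \cite{Mi} allows its $L^q$ norms to grow linearly in $q$. In one dimension, Hauray \cite{Ha} proved a weak--strong stability estimate in which only one of the two densities has to be bounded.

Negative results have been harder to obtain. Majda, Majda and Zheng \cite{MMZ} found non-unique solutions for a one-dimensional plasma, but these involve concentrations of charge. The problem of finding non-uniqueness in a natural class of finite energy solutions was recently formulated by Nguyen \cite[Section 7.3]{Ng}; for dimension three see the preprint \cite{3D}. The closest result to ours is due to Iacobelli \cite{Ia}, who proves non-uniqueness for the \emph{forced} one-dimensional equation on the whole space.

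Our main theorem answers Q1 in the negative, with no forcing.

\begin{thm}\label{thm:main}
Consider \eqref{eq:VP} on $\R$ or on $\T$, and let $M,T>0$. There is a compactly supported $f_0\ge0$ of mass $M$, of class $C^\infty$ outside a single point, with
\[
f_0\in L^p\quad\text{for every }1\le p<2,
\]
which is the initial datum of a continuum of global weak solutions, no two of which agree on $[0,T]$. Each of them has compact support at all times, conserves the energy, and is the transport of $f_0$ by the measure preserving DiPerna--Lions flow of its field $(v,E)$.
\end{thm}

To show that the exponent cannot be improved, and so complete the answer to Q2, we also include a proof of the following statement.

\begin{prop}\label{prop:L2}
On $\R$ or on $\T$, every nonnegative $f_0\in L^1\cap L^2$ is the initial datum of exactly one weak solution.
\end{prop}

\begin{rem}
Some comments on Theorem \ref{thm:main} are in order.
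\begin{enumerate}
\item All the solutions conserve every Casimir $\int\beta(f)\,dx\,dv$. Thus neither renormalization nor the conservation of energy and entropy selects one of them.
\item Each solution is a limit of classical solutions of \eqref{eq:VP} whose data converge to $f_0$ in every $L^p$ with $p<2$. Smoothing the datum is therefore not a selection principle either.
\item The role of the exponent $2$ is explained by the symmetry $f\mapsto\lambda^{-1}f(t,x/\lambda,v/\lambda)$. It leaves time unchanged and multiplies the $L^p$ norm by $\lambda^{2/p-1}$.
\item The construction depends on the force being attractive. We need small clusters to hold together, and we need them to cross each other many times. It says nothing about the repulsive equation.
\end{enumerate}
\end{rem}

Let us describe the proof. The datum is a sum of levels of rapidly decreasing size. Each level consists of three concentrated clusters of equal mass, close to the motion in which the middle one rests and the other two oscillate through it. This motion is exponentially unstable, and the instability shifts the phase of the oscillation. We compare two solutions which initially differ only at a very deep level, and pass their phase difference outwards one level at a time. The times needed for these steps are summable.

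There are two obstacles. First, the field outside a one-dimensional system depends only on its mass, so its phase cannot be felt from a distance. We therefore shoot the whole inner system through the next level. To leading order it acts there as a point mass. The first correction is a quadrupole term, which turns out to be proportional to the phase. Second, the inner system is pulled back, and later passages, over which we have no control, could cancel the effect of the first one. A high speed delays the return but weakens the signal. The exponential instability resolves this conflict: if $\ell$ is the ratio of consecutive length scales, the signal has size roughly $\ell^3$ and is amplified in time $O(|\log\ell|)$, so a speed $|\log\ell|^2$ is enough.

That errors may travel from arbitrarily small scales to large ones in finite time is an idea of Lorenz \cite{Lor}. For fluids, instability was turned into non-uniqueness by Vishik \cite{Vi}, and a transfer between widely separated scales was used by Coiculescu and Palasek \cite{CP}. The unstable dynamics of three sheets is known from the work of Lehtihet and Miller \cite{LM}. Our replacement of points by small clusters is analogous to the localization of vortices by Marchioro and Pulvirenti \cite{MP}.

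Sections \ref{sec:main}--\ref{sec:proof} contain the proof of Theorem \ref{thm:main}, and Section \ref{sec:L2} that of Proposition \ref{prop:L2}. We use the following conventions.
\begin{itemize}
\item A \emph{classical solution} has a nonnegative datum in $C_c^\infty$. Such solutions are global and unique, because the velocity support, and hence $\rho$, stays bounded on bounded time intervals. We call their characteristics \emph{particles}.
\item If the datum is a sum of nonnegative functions, each summand is transported by the flow and is called a \emph{part}. The average over the particles of a part, with respect to its normalized mass, is $\av{\cdot}$.
\item For small $\ell>0$ we put $V=V(\ell)=|\log\ell|^2$. The symbol $o(1)$ refers to $\ell\to0$ and is uniform in all other data. Until Section \ref{sec:L2}, the constants $C$ and those in $O(\cdot)$ are absolute unless stated otherwise.
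\item We fix an even probability density $\psi\in C_c^\infty(\R^2)$ supported in the unit disc. An \emph{$\varepsilon$-bump} is a translate of $\varepsilon^{-2}\psi(\cdot/\varepsilon)$.
\end{itemize}

\section{The Main Proposition}\label{sec:main}

To treat both geometries together we work on $\R$ with the field
\begin{equation}\label{eq:kappa}
E=-\tfrac12\sign*\rho+\kappa\,(x-\bar x(t)),
\end{equation}
where $\kappa\ge0$ is a parameter and $\bar x$ is the centre of mass. The isolated case is $\kappa=0$. If $\kappa$ equals the total mass and the spatial support has diameter less than $1$, then \eqref{eq:kappa} is the periodic field. The rescaling
\[
S_{\lambda,\vartheta}f(t,x,v)=\frac1{\lambda\vartheta}\,f\Big(\frac t\vartheta,\frac x\lambda,\frac{\vartheta v}\lambda\Big)
\]
multiplies the mass by $\lambda/\vartheta^2$ and replaces $\kappa$ by $\kappa/\vartheta^2$.

Two elementary facts will be used throughout. The relative acceleration of two particles is bounded by the mass between them plus $\kappa$ times their distance. A part lying entirely on one side of another exerts on it a force independent of $x$, and such a force has no effect on relative positions.

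Three point sheets $q_{-1},q_0,q_1$ of unit mass obey
\begin{equation}\label{eq:three}
\ddot q_j=\tfrac12\sum_{i\ne j}\sign(q_i-q_j).
\end{equation}
We call a solution \emph{transversal} if no two sheets ever have both the same position and the same velocity. A transversal solution is the only one with its initial data, since its state at any time determines the order of the sheets immediately afterwards. In the relative coordinates
\[
y=\tfrac12(q_1-q_{-1}),\qquad z=q_0-\tfrac12(q_1+q_{-1}),
\]
the system becomes
\begin{equation}\label{eq:yz}
\ddot y=-\sign y\,\big(1-\tfrac12\mathbf 1_{|y|<|z|}\big),\qquad
\ddot z=-\tfrac32\sign z\;\mathbf 1_{|y|<|z|}.
\end{equation}
It conserves $H=\dot y^2+\frac13\dot z^2+|y|+\max\{|y|,|z|\}$. A state is \emph{admissible with phase $\varphi$} if it is the state at time $-6/5$ of a motion
\begin{equation}\label{eq:arc}
|y(t)|=A-\tfrac12(t-\varphi)^2,\qquad z(t)=\zeta+pt,\qquad
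|A-1|,\,|\varphi|,\,|\zeta|,\,|p|\le\tfrac1{100}.
\end{equation}
For $|t|\le6/5$ we then have $|y|>|z|$, so \eqref{eq:arc} solves \eqref{eq:yz} with no crossings. The four parameters depend continuously on the state.

A \emph{cluster} is a part of unit mass. If $X$ is its centre of mass and $x$ one of its particles, we write $\chi=x-X$. Its \emph{internal energy} is
\[
\En=\tfrac12\av{\dot\chi^2}+\tfrac14\av{\av{|x-x'|}},
\]
where $x,x'$ run independently over the cluster. Note that $\av{|\chi|}\le4\En$. In the next definition, $c_0\in(0,\frac1{100})$ is the absolute constant of Lemma \ref{lem:amplify}.

\begin{defn}\label{def:pair}
Two classical solutions $f,\tilde f$ with parameter $\kappa$ form an \emph{$(\ell,\kappa)$-pair} if they have the same mass, centre of mass and momentum, and if the following holds for some $t_*\in[6/5,10|\log\ell|]$.
\begin{enumerate}
\item[(a)] Each initial datum is the sum of three clusters supported in $\{|x|,|v|\le2\}$ and of a \emph{remainder} of mass at most $\ell^{1/2}$ supported in $\{|x|\le V,\ |v|\le2V\}$.
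\item[(b)] In each solution, at time $t_*-6/5$, the three clusters have internal energies at most $\ell$ and their centres of mass are in an admissible state.
\item[(c)] The phases of these two states satisfy $|\varphi-\tilde\varphi|\ge c_0$.
\end{enumerate}
\end{defn}

The inductive step shrinks a pair and adds \emph{the same} three bumps to both of its members.

\begin{prop}[Main Proposition]\label{prop:main}
There is $\ell_*>0$ and, for each $\ell\in(0,\ell_*]$, a number $\varepsilon(\ell)\in(0,\ell^{10}]$ with the following property. Let
\[
\ell'\in[\ell/2,\ell],\qquad 0<\varepsilon\le\varepsilon(\ell),\qquad 0\le\kappa\le\varepsilon(\ell),\qquad V=V(\ell),
\]
and let $(f,\tilde f)$ be an $(\ell',\kappa/V^2)$-pair. Then there are a translation $\mathcal T$ of phase space and a sum $B$ of three $\varepsilon$-bumps such that the solutions with data
\begin{equation}\label{eq:newdata}
g_0=\mathcal TS_{\ell,1/V}f_0+B,\qquad \tilde g_0=\mathcal TS_{\ell,1/V}\tilde f_0+B
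\end{equation}
form an $(\ell,\kappa)$-pair.
\end{prop}

It is essential that $\varepsilon(\ell)$ does not depend on the pair, and in particular not on its regularity.

\begin{proof}[Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:main}]
\emph{Parameters.} Fix a small $\ell_0\le\ell_*$ and put $\varepsilon_n=2^{-n}\varepsilon(\ell_0)$. Let $\ell_n=\ell_{n-1}/2$ if $\varepsilon_n\le\varepsilon(\ell_{n-1}/2)$, and $\ell_n=\ell_{n-1}$ otherwise. Then $\ell_n\to0$ and $\varepsilon_n\le\varepsilon(\ell_n)$. Set
\[
V_n=V(\ell_n),\qquad\lambda_n=\ell_0\cdots\ell_{n-1},\qquad\vartheta_n=(V_0\cdots V_{n-1})^{-1}.
\]
If $0\le\kappa\le\varepsilon_0$, then $\kappa\vartheta_n^2\le\varepsilon_n$ for all $n$.

\emph{Finitely many levels.} Fix $N$. Place three $\varepsilon_N$-bumps in the admissible state with $A=1$, $\zeta=p=0$ and phase $0$, with zero centre of mass and momentum. Do the same with phase $c_0$. This gives an $(\ell_N,\kappa\vartheta_N^2)$-pair with $t_*=6/5$. After $N$ applications of Proposition \ref{prop:main} we obtain an $(\ell_0,\kappa)$-pair $(f^N,\tilde f^N)$, with a time $t_*^N\le10|\log\ell_0|$.

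Both data are sums of levels $n=0,\dots,N$, and they differ only at level $N$. Level $n$ is the image under $S_{\lambda_n,\vartheta_n}$ of three $\varepsilon_n$-bumps. Its $L^p$ norm is at most
\begin{equation}\label{eq:Lp}
C\varepsilon_n^{-2}\lambda_n^{2/p-1}\vartheta_n^{-2}=C\varepsilon_0^{-2}\prod_{k<n}4\ell_k^{2/p-1}V_k^2 .
\end{equation}
For every $p<2$ the factors tend to zero, so \eqref{eq:Lp} is summable in $n$. By Definition \ref{def:pair}(a), the levels from $n$ onwards lie in a set of diameter at most $C\lambda_nV_n/\vartheta_n$, which tends to zero. Pass to a subsequence along which $t_*^N$ and the centre of every bump converge. Then $f_0^N$ and $\tilde f_0^N$ converge in every $L^p$, $p<2$, to the same function $f_0\ge0$. It has compact support and is smooth except at the point where the levels accumulate.

\emph{The line.} Take $\kappa=0$. For a solution $f$ let
\begin{equation}\label{eq:Q}
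Q_f(t)=\int(x-\bar x)(v-\dot{\bar x})f\,dx\,dv,\qquad
\mathcal R(f,t)=Q_f(t+1)-2Q_f(t)+Q_f(t-1).
\end{equation}
By Lemma \ref{lem:read} below, with $F=0$, the numbers $\mathcal R(f^N,t_*^N)$ and $\mathcal R(\tilde f^N,t_*^N)$ are bounded and differ by at least $c_0$, if $\ell_0$ is small. We may assume that they converge. Let $\gamma$ lie strictly between the two limits.

Classical solutions depend continuously on their data. Hence, for large $N$, some convex combination of $f_0^N$ and $\tilde f_0^N$ generates a solution $h^N$ with $\mathcal R(h^N,t_*^N)=\gamma$. These data also converge to $f_0$. By Lemma \ref{lem:compact}, a subsequence of $h^N$ converges to a weak solution $f^\gamma$ with datum $f_0$, transported by its flow. The supports of the $h^N$ are uniformly bounded on bounded time intervals, and the functions $Q_{h^N}$ are equicontinuous. Therefore $f^\gamma$ conserves the energy and $\mathcal R(f^\gamma,\lim t_*^N)=\gamma$. Different values of $\gamma$ thus give solutions which differ before time $10|\log\ell_0|+2$. A final rescaling adjusts the mass to $M$ and makes this time smaller than $T$.

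\emph{The circle.} The mass $M_N=3\sum_{n\le N}\lambda_n\vartheta_n^{-2}\le4$ is known before the construction starts, so we may take $\kappa=M_N/L$ with $L\ge4/\varepsilon_0$. Up to time $10|\log\ell_0|+2$ all the supports above have diameter bounded in terms of $\ell_0$, and we take $L$ larger than this bound. For every $\vartheta$, the map $S_{1/L,\vartheta}$ then produces periodic solutions on the rescaled time interval. We continue them as classical solutions on $\T$. Choose $\vartheta$ so that the limiting mass is $M$. Then $\vartheta\to0$ as $L\to\infty$, and we conclude as before.
\end{proof}

\section{Preliminary lemmas}

The first lemma is the standard passage to the limit.

\begin{lemma}\label{lem:compact}
Let $f^k$ be classical solutions of \eqref{eq:VP} whose data converge to $f_0$ in $L^1\cap L^p$, with $1<p<\infty$. Then a subsequence converges narrowly at every time to a weak solution $f$ with datum $f_0$ and $\|f(t)\|_{L^p}\le\|f_0\|_{L^p}$. Moreover $f$ is the transport of $f_0$ by the DiPerna--Lions flow of $(v,E)$.
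\end{lemma}

\begin{proof}
The data are tight and the accelerations are uniformly bounded. By the Arzel\`a--Ascoli theorem, a subsequence converges narrowly, locally uniformly in time. The $L^p$ norms of the $f^k$ are conserved, which gives the bound on $f$. In particular $\rho(t)$ has no atoms, so $E^k\to E$ pointwise and boundedly. Since $f^k\rightharpoonup f$ in $L^p_{\rm loc}$, the equation passes to the limit.

The fields $(v,E^k)$ are divergence free, have uniformly linear growth, and converge in $L^1_{\rm loc}$ to $(v,E)\in L^\infty_tW^{1,1}_{\rm loc}$. Under these conditions the stability theorem of DiPerna and Lions \cite{DL} states that the solutions of the transport equations converge to the renormalized solution of the limit equation. That solution is the transport of $f_0$ by the measure preserving flow.
\end{proof}

The second lemma says that clusters of small internal energy move like points.

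\begin{lemma}[Cohesion]\label{lem:cohesion}
Let $q$ be a transversal solution of \eqref{eq:three} on $[0,T]$. Consider a sequence of systems of three clusters, moving under their own gravity and an additional force $G$. Let $X=(X_{-1},X_0,X_1)$ be the centres of mass and $\En$ the sum of the internal energies. Suppose that along the sequence
\[
(X,\dot X)(0)\to(q,\dot q)(0),\qquad\En(0)\to0,\qquad\int_0^T\av{(1+|\dot\chi|)|G|}\,dt\to0
\]
for each cluster. Then $\En\to0$ uniformly and $X\to q$ in $C^1([0,T])$.
\end{lemma}

\begin{proof}
Let $d=\min_{i\ne j}|X_i-X_j|$. If $x$ belongs to cluster $j$ and $x'$ to cluster $i$, then $\sign(x'-x)=\sign(X_i-X_j)$ unless $|x-X_j|+|x'-X_i|\ge d$. By Chebyshev's inequality, the exceptional pairs have measure at most $4\En/d$. Thus the force of cluster $i$ on cluster $j$ differs from the constant $\frac12\sign(X_i-X_j)$ by $O(\sqrt{\En/d})$ in mean square. Neither the self-force nor a constant force changes the internal energy. Hence
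\[
\dot\En\le C\frac{\En}{\sqrt d}+\sum_j\av{|\dot\chi||G|}_j,\qquad
\ddot X_j=\tfrac12\sum_{i\ne j}\sign(X_i-X_j)+O\big(\sqrt{\En/d}\big)+\av G_j .
\]
Consider the maximal initial interval on which $(X,\dot X)$ stays within a small fixed distance of $(q,\dot q)$. The solution $q$ has finitely many crossings. Near each of them the relevant difference $X_i-X_j$ is monotone with speed bounded below, and away from them $d$ is bounded below. So $\int d^{-1/2}dt$ is bounded in terms of $q$.

Gronwall's lemma now gives $\En\to0$ on this interval, and the errors in the equation for $X$ tend to zero in $L^1$. Every subsequential $C^1$ limit of $X$ is transversal and solves \eqref{eq:three}, so it equals $q$. Consequently the maximal interval is eventually all of $[0,T]$.
\end{proof}

\section{The building block}

We need two properties of the three-sheet system: it converts a tiny asymmetry into a phase shift, and its phase can be recovered from the quantity $Q$ in \eqref{eq:Q}.

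\begin{lemma}[Amplification]\label{lem:amplify}
There are $c_0,\theta\in(0,\frac1{100})$ with the following property. Let $0<|b|\le\theta$, and let $(y,z)$ and $(\tilde y,\tilde z)$ solve \eqref{eq:yz} with initial data satisfying
\[
|y-1|+|\dot y|\le|b|^{1/2},\quad|\tilde y-1|+|\dot{\tilde y}|\le|b|^{1/2},\quad
|z|+|\dot z|\le\theta|b|,\quad|\tilde z|+|\dot{\tilde z}-b|\le\theta|b| .
\]
Then there is $t_*\in[2,\frac52\log(1/|b|)]$ such that both solutions are transversal on $[0,t_*]$ and admissible at time $t_*-6/5$. The bounds in \eqref{eq:arc} hold with $\frac1{200}$ in place of $\frac1{100}$, and the phases differ by at least $2c_0$.
\end{lemma}

\begin{proof}
While $z$ and $\dot z$ are small, the motion consists of arcs on which $|y|>|z|$, separated by short collisions. Number the arcs by $k\ge0$. On the $k$-th arc $y$ is a parabola and $z$ is affine, and we extend both as polynomials. Let $a_k$ be the time of the apex and $a_k\pm v_k$ the zeros of the parabola. Let $p_k$ be the slope of $z$, and $z_k$ its value at $a_k+v_k$. Conservation of energy gives $v_k^2=H-p_k^2/3$. With
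\[
v=\sqrt H=\sqrt2+O(|b|^{1/2}),\qquad P_k=2vp_k,\qquad r_k=|z_k|+|P_k|,
\]
we obtain
\begin{equation}\label{eq:vk}
v_k=v-\frac{P_k^2}{24v^3}+O(r_k^4).
\end{equation}

\emph{One collision.} Suppose that $r=r_k$ is small. Shift time so that $a_k+v_k=0$. By symmetry we may assume that the incoming parabola is $y=v_kt+t^2/2$. The accelerations are bounded, so for $|t|\le Cr$ we have $y=vt+O(r^2)$ and $z=z_k+O(r^2)$. The collision takes place within this interval. Up to errors supported there and of size $O(r^2)$ in $L^1$, equation \eqref{eq:yz} reads
\[
\ddot y=-\sign t+\tfrac12\sign t\;\mathbf 1_{|t|<|z_k|/v},\qquad
\ddot z=-\tfrac32\sign z_k\;\mathbf 1_{|t|<|z_k|/v}.
\]
(If $z$ changes sign in the interval, then $z_k=O(r^2)$ and the collision lasts only $O(r^2)$.) Integrating twice, we find the outgoing arc:
\[
y=\big(v_k+O(r^2)\big)t-\frac{t^2}2-\frac{z_k^2}{2v^2}+O(r^3),\qquad
z=z_k+O(r^3)+\Big(p_k-\frac{3z_k}v+O(r^2)\Big)t .
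\]
The first zero of this parabola is at $z_k^2/(2v^3)+O(r^3)$, and the second comes $2v_{k+1}$ later. Together with \eqref{eq:vk}, this gives
\begin{align}
\begin{pmatrix}z_{k+1}\\P_{k+1}\end{pmatrix}&=\begin{pmatrix}-5&1\\-6&1\end{pmatrix}\begin{pmatrix}z_k\\P_k\end{pmatrix}+O(r_k^2),\label{eq:map}\\
a_{k+1}-a_k&=2v+\frac{12z_k^2-P_k^2-P_{k+1}^2}{24v^3}+O(r_k^3).\label{eq:apex}
\end{align}
During the collision $|\dot y|$ is close to $\sqrt2$ and $\dot z$ is small, so all crossings are transversal.

\emph{Iteration.} Put $\Lambda=2+\sqrt3$. The matrix in \eqref{eq:map} has eigenvalues $-\Lambda$ and $-1/\Lambda$, with eigenvectors $(1,3-\sqrt3)$ and $(1,3+\sqrt3)$. We have $\sum_{i<k}\Lambda^{k-i}(r_0\Lambda^i)^2\le C(r_0\Lambda^k)^2$. By induction, as long as $r_0\Lambda^k$ is small, $r_k\le Cr_0\Lambda^k$ and $(z_k,P_k)$ differs from the linear iterate by $O((r_0\Lambda^k)^2)$.

Let $\delta$ be a small absolute constant, let $\theta$ be small in terms of $\delta$, and let $n$ be the largest integer with $|b|\Lambda^n\le\delta$. For the first solution $r_0\le C\theta|b|$, so \eqref{eq:apex} gives
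\[
a_n-a_0-2nv=O(\theta^2\delta^2).
\]
For the second, $(\tilde z_0,\tilde P_0)=\sqrt2\,b\,\big((1,2)+O(\theta^{1/2})\big)$. The coefficient of $(1,2)$ along the unstable eigenvector is $\frac12(1+3^{-1/2})$. Hence, for some $u$ with $|b|\le|u|\le2|b|$,
\[
(\tilde z_k,\tilde P_k)=u(-\Lambda)^k(1,3-\sqrt3)+O\big(|b|+b^2\Lambda^{2k}\big),\qquad k\le n .
\]
Along the unstable eigenvector we have
\[
P_k^2+P_{k+1}^2=\big((3-\sqrt3)^2+(3+\sqrt3)^2\big)z_k^2=24z_k^2 .
\]
Summing \eqref{eq:apex}, we get
\[
\tilde a_n-\tilde a_0-2n\tilde v=-\frac{u^2}{2\tilde v^3}\sum_{k<n}\Lambda^{2k}+O(|b|\delta+\delta^3).
\]
The main term lies between $-C\delta^2$ and $-\delta^2/C$. Also $|a_0-\tilde a_0|+n|v-\tilde v|\le C|b|^{1/2}\log(1/|b|)$. Choosing first $\delta$ and then $\theta$, and enlarging $C$, we obtain
\[
\delta^2/C\le|\tilde a_n-a_n|\le C\delta^2 .
\]
Take $t_*=a_n$. The phases are $0$ and $\tilde a_n-a_n$, and for both solutions $A-1$, $\zeta$ and $p$ are $O(\delta)$. The bounds on $t_*$ follow from $2\sqrt2/\log\Lambda<5/2$.
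\end{proof}

In the next lemma we allow for a weak tidal force, which will be produced by the next level.

\begin{lemma}[Reading the phase]\label{lem:read}
Let $\ell'\in[\ell/2,\ell]$, $V=V(\ell)$ and $\kappa'\le\ell$. Let $f$ be a member of an $(\ell',\kappa')$-pair, with phase $\varphi$. On $I=[t_*-6/5,t_*+6/5]$, modify its evolution by an additional force $F$ such that any two particles satisfy
\begin{equation}\label{eq:tidal}
\int_I|F(t,x_1(t))-F(t,x_2(t))|\,dt\le6V^{-2}\sup_I|x_1-x_2| .
\end{equation}
Let $\xi$ denote position relative to the centre of mass. Then, on $I$,
\begin{equation}\label{eq:xi}
|\xi|\le CV^2,\qquad|\dot\xi|\le CV,\qquad\av{\xi^2}\le C,\qquad Q_f(t_*+t)=Q^\circ(t)+o(1),
\end{equation}
where $Q^\circ$ is a cubic polynomial with bounded coefficients satisfying
\begin{equation}\label{eq:second}
Q^\circ(1)-2Q^\circ(0)+Q^\circ(-1)=-6\varphi .
\end{equation}
\end{lemma}

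\begin{proof}
The total mass is at most $4$ and $t_*\le CV^{1/2}$. So at the beginning of $I$, relative positions and velocities are $O(V)$ and $O(V^{1/2})$ among the particles of the three clusters. Among all particles they are $O(V^2)$ and $O(V)$. These bounds persist on $I$, since the contribution of \eqref{eq:tidal} to $\sup_I|x_1-x_2|$ can be absorbed.

Pass to an accelerated frame by subtracting, from both $F$ and the $\kappa'$-term, their values along one fixed particle of a cluster. Let $G$ be what is left of them, plus the force of the remainder. Every particle of the clusters satisfies
\[
\int_I(1+|\dot\chi|)|G|\,dt\le CV^{1/2}\big(V^{-1}+\ell V+\ell^{1/2}\big)=o(1).
\]
The admissible states form a compact set. By Lemma \ref{lem:cohesion}, the internal energies are therefore $o(1)$ on $I$, and the relative motion of the centres is \eqref{eq:arc} up to $o(1)$ in $C^1$. At the beginning of $I$ we have $\av{\chi^2}\le CV\av{|\chi|}\le CV\ell$. Since $\av{\dot\chi^2}=o(1)$, it follows that $\av{\chi^2}=o(1)$ throughout $I$. The remainder contributes $O(\ell^{1/2}V^4)$ to all moments of order at most two.

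This proves \eqref{eq:xi}, with the value of $Q$ for three point sheets:
\[
Q^\circ(t)=2y\dot y+\tfrac23z\dot z=(t-\varphi)^3-2A(t-\varphi)+\tfrac23p(\zeta+pt).
\]
Only the cubic term contributes to the second difference, which gives \eqref{eq:second}.
\end{proof}

\section{The perturbation}\label{sec:pert}

We now take $\ell,\ell',\varepsilon,\kappa$ and $(f,\tilde f)$ as in Proposition \ref{prop:main}. In this section we only use that $\ell$ is small and that $\varepsilon,\kappa\le\ell^{10}$.

\subsection{Definition of the new data}

Let $t_*,\varphi,\tilde\varphi$ be the time and the phases of the given pair. We call the first summand in \eqref{eq:newdata} the \emph{inner system}. Its units of length, time and velocity are $\ell$, $1/V$ and $\ell V$, and its mass $m$ lies between $3\ell V^2$ and $4\ell V^2$. Set
\[
t_0=\frac{t_*-6/5}V,\qquad t_1=\frac{t_*+6/5}V=o(1),\qquad\eta=\ell^3V .
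\]
We first define a reference motion of four point sheets under their mutual gravity. Three of them, $X_{-1}^*,X_0^*,X_1^*$, have unit mass, and the fourth, $W^*$, has mass $m$. At time $t_1$ we prescribe
\begin{equation}\label{eq:final}
X_j^*=j,\qquad\dot X_{\pm1}^*=0,\qquad\dot X_0^*=3\eta\varphi,\qquad W^*=\tfrac65,\qquad\dot W^*=V,
\end{equation}
and we solve backwards. The accelerations are at most $2$, so on $[0,t_1]$
\begin{equation}\label{eq:rough}
X_j^*=j+o(1),\qquad\dot X_j^*=o(1),\qquad W^*=Vt-t_*+o(1),\qquad\dot W^*=V+o(1).
\end{equation}
Thus the only crossings are those of $W^*$ with each $X_j^*$. They occur at times $T_j^*$ with $VT_j^*=t_*+j+o(1)$, at relative speeds $V_j=V+o(1)$.

Let $B$ be the sum of the $\varepsilon$-bumps centred at $(X_j^*,\dot X_j^*)(0)$. These are the three new clusters. Let $\mathcal T$ move the centre of mass and mean velocity of the inner system to $(W^*,\dot W^*)(0)$. The same translation does this for $f$ and for $\tilde f$.

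\subsection{Estimates for the passage}

The following estimates hold for both $g$ and $\tilde g$. We denote by $w$ the particles of the inner system, by $W$ their centre of mass, and by $X_j$ the centres of the new clusters.

Up to time $11|\log\ell|$ all accelerations are at most $3$. Initially each of the four parts has diameter $o(1)$ in phase space. Hence every particle obeys the estimate \eqref{eq:rough} for the corresponding reference sheet. It follows that:
\begin{itemize}
\item until time $t_0$ the inner system lies to the left of the new clusters, so its relative motion is exactly the rescaled motion of $f$, respectively $\tilde f$;
\item between $t_0$ and $t_1$ each inner particle passes each new particle once, at relative speed at least $V/2$;
\item the new clusters do not meet each other before $t_1$.
\end{itemize}

A new particle stays between two inner particles $w_1,w_2$ for a time at most $2V^{-1}\sup_{[t_0,t_1]}|w_1-w_2|$. The new clusters have total mass $3$. In the units of the inner system, their force therefore satisfies \eqref{eq:tidal}. Writing $\xi=w-W$ and returning to the present units, Lemma \ref{lem:read} gives on $[t_0,t_1]$
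\begin{equation}\label{eq:inner}
|\xi|+|\dot\xi|\le C\ell V^2,\qquad\av{\xi^2}\le C\ell^2,\qquad
m\av{\xi\dot\xi}(T_j^*)=\ell^3V^3\big(Q^\circ(j)+o(1)\big).
\end{equation}

Let $T_j(w)$ be the time at which $w$ meets $X_j$, and $T(w,x)$ the time at which it meets a particle $x$ of cluster $j$.

\begin{lemma}\label{lem:thin}
On $[0,t_1]$ each new cluster satisfies $\En+\av{\chi^2}\le C\varepsilon$. Moreover
\[
\av{\av{|T(w,x)-T_j(w)|}}\le C\sqrt\varepsilon .
\]
\end{lemma}

\begin{proof}
Let $Z=\sup_{[0,t_1]}(\En+\av{\chi^2})$ for cluster $j$. The other two clusters exert a constant force on it, so
\[
\dot\En=\tfrac m2\av{\av{\dot\chi\,(\sign(w-x)-\sign(w-X_j))}}+\kappa\av{\chi\dot\chi}.
\]
For fixed $w$ and $x$, the difference of signs vanishes outside the interval between $T_j(w)$ and $T(w,x)$. This interval has length at most $2|\chi(T_j(w))|/V$. On it, $|\dot\chi|\le(|\dot\chi|+C|\chi|)(T_j(w))$. Since $T_j(w)$ does not depend on $x$, we can integrate in time, average in $x$ and then average in $w$. The first term thus contributes at most $CZ/V$.

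The second term and the derivative of $\av{\chi^2}$ are at most $CZ$. Hence $Z\le C\varepsilon+C(V^{-1}+t_1)Z$, which gives $Z\le C\varepsilon$. The last claim follows from the bound on the length of the interval.
\end{proof}

\begin{lemma}[The quadrupole term]\label{lem:flyby}
For $j=-1,0,1$,
\[
X_j(t_1)=X_j^*(t_1)+o(\eta),\qquad\dot X_j(t_1)=\dot X_j^*(t_1)-\eta\,Q^\circ(j)+o(\eta).
\]
\end{lemma}

\begin{proof}
The force between two particles only changes when they cross. Define
\[
s_j=T_j(w)-T_j^*,\qquad D_j(t)=\tfrac12\av{(t-T_j(w))_+^2-(t-T_j^*)_+^2}.
\]
Integrating the equations for the centres of mass twice gives
\begin{equation}\label{eq:D}
X_j-X_j^*=mD_j+O(\ell^5),\qquad W-W^*=-\sum_jD_j+O(\ell^5)\qquad\text{in }C^1([0,t_1]).
\end{equation}
The errors come from the $\kappa$-term and from replacing $T(w,x)$ by $T_j(w)$, using Lemma \ref{lem:thin}. Since $t_1-T_j^*\le3/V$, Taylor's formula gives
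\begin{equation}\label{eq:Dbound}
|D_j|\le\frac3V|\av{s_j}|+\av{s_j^2},\qquad\dot D_j(t_1)=-\av{s_j}.
\end{equation}

Let $e=\sup_{[0,t_1]}\big(|W-W^*|+\sum_j|X_j-X_j^*|\big)$. We already know that $e$ and $s_j$ are $o(1)$. Expand the equation $W+\xi=X_j$, which holds at time $T_j(w)$, around $T_j^*$. All accelerations are bounded, so
\[
(V_j+\dot\xi)s_j+\xi=O(s_j^2+e),
\]
where $\xi$ and $\dot\xi$ are evaluated at $T_j^*$. By \eqref{eq:inner}, $|s_j|\le C(|\xi|+e)/V$ and
\[
s_j=-\frac\xi{V_j}+\frac{\xi\dot\xi}{V_j^2}+O\Big(\ell^3V^3+\frac{s_j^2+e}V\Big).
\]
The first term has zero average. Therefore
\begin{equation}\label{eq:s}
\av{s_j^2}\le C\,\frac{\ell^2+e^2}{V^2},\qquad
\av{s_j}=\frac{\av{\xi\dot\xi}}{V_j^2}+O\Big(\frac{\ell^2}{V^3}+\frac eV\Big).
\end{equation}
Since $|\av{\xi\dot\xi}|\le C\ell^2V$, estimates \eqref{eq:D}--\eqref{eq:s} give $e\le C(\ell^2+e)/V^2$. Hence $e$ and $|D_j|$ are $O(\ell^2/V^2)$. It follows that $X_j-X_j^*=O(\ell^3)=o(\eta)$. By \eqref{eq:inner} and \eqref{eq:s},
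\[
m\av{s_j}=\eta\big(Q^\circ(j)+o(1)\big)+O(\ell^3/V).
\]
The formula for $\dot X_j(t_1)$ now follows from \eqref{eq:D} and \eqref{eq:Dbound}.
\end{proof}

\section{Proof of the Main Proposition}\label{sec:proof}

The data \eqref{eq:newdata} have the same mass, centre of mass and momentum. Their remainder is the inner system, of mass $m\le\ell^{1/2}$. Condition (a) of Definition \ref{def:pair} follows from \eqref{eq:rough} at $t=0$.

Let $(y,z)$ and $(\tilde y,\tilde z)$ be the relative coordinates of the centres of the new clusters in $g$ and $\tilde g$. We combine Lemma \ref{lem:flyby} with \eqref{eq:final} and \eqref{eq:second}. At time $t_1$, both solutions satisfy $|y-1|+|\dot y|=O(\eta)$ and $z=o(\eta)$. For the velocities of the middle cluster we find
\begin{align*}
\dot z&=3\eta\varphi+\tfrac\eta2\big(Q^\circ(1)-2Q^\circ(0)+Q^\circ(-1)\big)+o(\eta)=o(\eta),\\
\dot{\tilde z}&=3\eta\varphi-3\eta\tilde\varphi+o(\eta).
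\end{align*}
Put $b=3\eta(\varphi-\tilde\varphi)$, so that $3c_0\eta\le|b|\le\eta$. We now fix $\ell_*$ so small that all the preceding estimates hold, that $|b|\ge\ell^3$, and that these two states satisfy the hypotheses of Lemma \ref{lem:amplify}.

At time $t_1$ the inner system lies to the right of the new clusters and recedes at relative speed at least $V/2$. Relative accelerations are at most $6$ and $V=|\log\ell|^2$, so it stays on their right until time $11|\log\ell|$. During this period the new clusters feel only their own gravity, a force independent of $x$, and the $\kappa$-term.

It remains to choose $\varepsilon(\ell)$. Fix $\ell\le\ell_*$ and suppose that no choice works. Then there is a sequence of admissible inputs, with $\varepsilon,\kappa\to0$, for which $(g,\tilde g)$ is not an $(\ell,\kappa)$-pair. Along a subsequence, $t_1$, $b$ and the two states of the centres at time $t_1$ converge. The limits still satisfy the hypotheses of Lemma \ref{lem:amplify}, with $|b|\ge\ell^3$. That lemma provides a time $t_\sharp\in[2,\frac{15}2|\log\ell|]$ and two transversal solutions of \eqref{eq:three}.

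By Lemma \ref{lem:thin}, the internal energies at time $t_1$ tend to zero. Lemma \ref{lem:cohesion} therefore applies on $[t_1,t_1+t_\sharp]$. At time $t_1+t_\sharp-6/5$ the internal energies tend to zero, and the relative coordinates of the centres converge to the two states given by Lemma \ref{lem:amplify}. These satisfy \eqref{eq:arc} with the bound $\frac1{200}$, and their phases differ by at least $2c_0$. So conditions (b) and (c) eventually hold, with the time $t_1+t_\sharp\le10|\log\ell|$. This contradiction proves Proposition \ref{prop:main}. \qed

\section{The square integrable case}\label{sec:L2}

We finally prove Proposition \ref{prop:L2}. Let $M$ be the mass of $f_0$. Lemma \ref{lem:compact} provides a solution $f$ with $\|f(t)\|_{L^2}\le\|f_0\|_{L^2}$. Its density need not be bounded. Instead we estimate its time averages along characteristics, in the spirit of Pfaffelmoser \cite{Pf}.

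We use the superposition principle \cite[Theorem 3.4]{AC}. It states that a narrowly continuous family of finite nonnegative measures, solving the continuity equation for a Borel field of at most linear growth, is the family of time marginals of a measure concentrated on integral curves. This applies to every weak solution of \eqref{eq:VP}.

In the periodic case we lift characteristics to $\R$ and extend $f$ periodically. For a characteristic $X$ of $f$, put
\[
\mu(t,r)=Mr+\int_{X(t)-r}^{X(t)+r}\rho(t,x)\,dx .
\]
In both geometries $|E(t,x)-E(t,X(t))|\le\mu(t,|x-X(t)|)$.

\begin{lemma}\label{lem:tube}
There is $c>0$, depending only on $M$ and $\|f_0\|_{L^2}$, such that the following holds. Let $k\ge1$ and $\tau=\tau_k=ck^{-1/3}$. Then for every $s\ge0$ and every characteristic $X$,
\[
\Gamma(r):=\int_s^{s+\tau}\mu(t,r)\,dt\le\frac r{50\tau}\qquad\text{for all }r\ge4^{-k}.
\]
\end{lemma}

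\begin{proof}
It suffices to show $\Gamma(r)\le r/(100\tau)$ for dyadic $r\ge4^{-k}$. For $r\ge1$ this follows from $\mu\le4Mr$ if $c$ is small. We proceed by downward induction. Let $r<1$ and suppose that the bound holds at all larger dyadic radii. Then $\Gamma(R)\le R/(50\tau)$ for every $R\ge2r$.

Let $X+h$ be another characteristic, and put $N=|h(s)|+\tau|\dot h(s)|$. We claim that
\begin{equation}\label{eq:time}
\big|\{t\in[s,s+\tau]:|h(t)|\le r\}\big|\le\tau\min\{1,8r/N\}.
\end{equation}
We may assume $N\ge8r$. With $R=\max\{2r,\sup_{[s,s+\tau]}|h|\}$ we have $\int|\ddot h|\le R/(50\tau)$. Hence $R\le50N/49$, and
\[
|h(t)-h(s)-(t-s)\dot h(s)|\le N/49,\qquad\tau|\dot h(t)-\dot h(s)|\le N/49 .
\]
If $|h|\le r$ at some time, the first inequality gives $2\tau|\dot h(s)|\ge N(1-\frac18-\frac1{49})$. The second then gives $\tau|\dot h|\ge2N/5$ throughout the interval, and \eqref{eq:time} follows.

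We integrate \eqref{eq:time} against $f(s)$. The set $\{N\le R\}$ has area $2R^2/\tau$ in phase space. By the Cauchy--Schwarz inequality, the characteristics with $N\le1$ contribute at most
\[
C\tau\|f_0\|_{L^2}\Big(\frac{r^2(1+\log(1/r))}\tau\Big)^{1/2}\le C\|f_0\|_{L^2}\,r\sqrt{k\tau}.
\]
On the line, those with $N>1$ contribute at most $8Mr\tau$. On the circle, at most $\tau|\dot h(s)|+4$ lifts of a given characteristic come within distance $r$ of $X$, and the contribution is at most $40Mr\tau$. Altogether
\[
\frac{\tau\Gamma(r)}r\le41M\tau^2+C\|f_0\|_{L^2}\,k^{1/2}\tau^{3/2},
\]
which is at most $1/100$ for small $c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:L2}]
Let $\tilde f$ be any weak solution with datum $f_0$. Represent $f$ and $\tilde f$ by measures on their characteristics, and glue these along the common initial marginal. We obtain a measure $\pi$ on pairs $(X,\tilde X)$ with equal initial position and velocity. Suppose that for some $k\ge2$ and some time $s$,
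\begin{equation}\label{eq:close}
|X-\tilde X|(s)\le4^{-k},\qquad\tau_k|\dot X-\dot{\tilde X}|(s)\le4^{-k}\qquad\pi\text{-a.e.}
\end{equation}
Let $R$ be the larger of $4^{-k}$ and the essential supremum of $\sup_{[s,s+\tau_k]}|X-\tilde X|$. It is finite because the fields are bounded. We have
\[
\ddot X-\ddot{\tilde X}=-\int\big(K(X-Y)-K(\tilde X-\tilde Y)\big)\,d\pi(Y,\tilde Y).
\]
The two arguments of $K$ differ by at most $2R$. The integrand is therefore at most $2R$ in absolute value, unless $X-Y$ is within $2R$ of a jump of $K$, in which case it is at most $1$. Thus $|\ddot X-\ddot{\tilde X}|\le\mu(t,2R)$, and Lemma \ref{lem:tube} gives
\[
\int_s^{s+\tau_k}|\ddot X-\ddot{\tilde X}|\,dt\le\frac R{25\tau_k}.
\]
It follows that $R\le2\cdot4^{-k}+R/25$, so $R\le3\cdot4^{-k}$. Since $\tau_{k-1}\le2\tau_k$, condition \eqref{eq:close} holds at time $s+\tau_k$ with $k-1$ in place of $k$.

At $s=0$ we may start from any index $n$. For fixed $k$, we conclude that $|X-\tilde X|\le4^{-k}$ up to time $\tau_{k+1}+\dots+\tau_n$, which tends to infinity with $n$. As $k$ is arbitrary, $X=\tilde X$ for $\pi$-almost every pair, and $f=\tilde f$.
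\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} L. Ambrosio and G. Crippa, Continuity equations and ODE flows with non-smooth velocity, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014).

\bibitem{CP} M. P. Coiculescu and S. Palasek, Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data, arXiv:2503.14699.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).

\bibitem{Ha} M. Hauray, Mean field limit for the one dimensional Vlasov--Poisson equation, arXiv:1309.2531.

\bibitem{Ia} M. Iacobelli, Non-uniqueness for the forced one-dimensional Vlasov--Poisson equation, arXiv:2610.31629.

\bibitem{Io} S. V. Iordanskii, The Cauchy problem for the kinetic equation of plasma, \emph{Trudy Mat. Inst. Steklov.} 60 (1961).

\bibitem{LM} H. E. Lehtihet and B. N. Miller, Numerical study of a billiard in a gravitational field, \emph{Physica D} 21 (1986).

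\bibitem{Loe} G. Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006).

\bibitem{Lor} E. N. Lorenz, The predictability of a flow which possesses many scales of motion, \emph{Tellus} 21 (1969).

\bibitem{MMZ} A. J. Majda, G. Majda and Y. Zheng, Concentrations in the one-dimensional Vlasov--Poisson equations I: Temporal development and non-unique weak solutions in the single component case, \emph{Physica D} 74 (1994).

\bibitem{MP} C. Marchioro and M. Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993).

\bibitem{Mi} E. Miot, A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system, \emph{Comm. Math. Phys.} 346 (2016).

\bibitem{Ng} Q.-H. Nguyen, Local well-posedness for Vlasov--Poisson with $L^{d+}$ initial density and fractional velocity regularity, arXiv:2607.24400.

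\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).

\bibitem{3D} \emph{Sharp nonuniqueness for the three-dimensional Vlasov--Poisson system}, preprint, arXiv:2612.09784.

\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Part I, arXiv:1805.09426.

\bibitem{ZM} Y. Zheng and A. Majda, Existence of global weak solutions to one-component Vlasov--Poisson and Fokker--Planck--Poisson systems in one space dimension with measures as initial data, \emph{Comm. Pure Appl. Math.} 47 (1994).

\end{thebibliography}

\end{document}
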